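\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\tO}{\widetilde O}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}

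\title[Sharp well-posedness of the hard phase model]{Sharp well-posedness of the free boundary hard phase model in Minkowski background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hard phase fluid is an irrotational relativistic fluid in which sound travels as fast as light. We find the Sobolev threshold for the motion of a bounded body of such a fluid with free boundary in Minkowski spacetime. Under the Taylor sign condition, the problem is locally well-posed in the sense of Hadamard when the velocity and the boundary lie in $H^s$ with $s\ge3$, the endpoint included. On the other hand, there is a compatible datum which satisfies the Taylor sign condition, belongs to $H^s$ for every $s<3$, and has no solution of class $H^s$ for any $s>5/2$. The obstruction is a parametric resonance between sound waves and surface waves.
\end{abstract}
\maketitle

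\section{Introduction}

We work in Minkowski spacetime $(\bbR^{1+3},m)$, with $m=\mathrm{diag}(-1,1,1,1)$ in the coordinates $(t,x)$ and with the speed of light equal to one. The hard phase model \cite{Ch} is the irrotational perfect fluid whose sound speed is also one. In the region $\Omega=\bigcup_t\{t\}\times\Omega_t$ which it occupies, the fluid is described by a future-directed timelike vectorfield $V$, called the velocity. The enthalpy $\sigma$ and the pressure $p$ are
\[
\sigma^2=-V_\mu V^\mu,\qquad p=\tfrac12(\sigma^2-1).
\]
For a body surrounded by vacuum, with lateral boundary $\partial\Omega$, the equations are
\begin{equation}\label{eq:main}
\begin{cases}
\nabla_\mu V^\mu=0,\quad dV=0&\text{in }\Omega,\\
p=0,\quad V\text{ is tangent to }\partial\Omega&\text{on }\partial\Omega .
\end{cases}
\end{equation}
The interior equations say that $(V^1,V^2,V^3)$ is curl free and that
\begin{equation}\label{eq:evol}
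\partial_tV^0=-\partial_iV^i,\qquad \partial_tV^i=-\partial_iV^0 .
\end{equation}
Let $D_V=V^\mu\nabla_\mu$. By \eqref{eq:evol}, the functions $D_V^jp$ can be computed from $V$ at a single time. They vanish on $\partial\Omega$, and this gives the compatibility conditions for the data. If $n$ is the outward spacetime unit normal, then $\nabla p=-an$ on $\partial\Omega$. The Taylor sign condition is $a>0$.

Miao, Shahshahani and Wu \cite[Theorem 1.1]{MSW} proved local existence and uniqueness for \eqref{eq:main} when $\Omega_0$ is diffeomorphic to a ball, $a>0$, and the data are sufficiently regular. Their explicit sufficient condition includes $V\in H^{11}$ and $D_V^{22}p\in L^2$, and they leave the optimal regularity aside \cite[Remark 1.2]{MSW}. The purpose of this paper is to determine it.

We first describe the data. Fix a smooth domain $\Omega_*\subset\bbR^3$ whose closure is diffeomorphic to a closed ball, and put $\Sigma=\partial\Omega_*$. Fix smooth collar coordinates $(y,z)\in\Sigma\times(-4,4)$ in which $\Omega_*$ is $\{z<0\}$. For $\eta:\Sigma\to(-1,1)$ let
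\[
\Phi_\eta(y,z)=(y,z+\varphi_0(z)\eta(y)),
\]
extended by the identity. Here $\varphi_0\in C_c^\infty(-4,4)$ equals one on $[-1,1]$ and $|\varphi_0'|\le\frac12$. We write the fluid domain as $\Phi_\eta(\Omega_*)$ and identify functions on it with their pullbacks to $\Omega_*$. Any $C^1$ domain diffeomorphic to a ball has this form for a suitable $\Omega_*$ and collar.

A \emph{state} is a pair $U=(\eta,V)$ such that $V^0>0$, the spatial part of $V$ is curl free on $\Phi_\eta(\Omega_*)$, $p=0$ on $\Sigma$, and for some $c_0>0$
\begin{equation}\label{eq:taylor}
|\eta|\le1-c_0,\qquad p\ge c_0\dist(\cdot,\Sigma)\quad\text{in }\Omega_* .
\end{equation}
The last inequality combines the Taylor sign condition with the requirement $\sigma>1$ of the model. Let $s=k+\theta>5/2$, with $k$ an integer and $0\le\theta<1$. We denote by $\calD^s$ the set of states with
\[
\eta\in H^s(\Sigma),\qquad V\in H^s(\Omega_*),\qquad D_V^jp|_\Sigma=0\ \ (j<k),\qquad D_V^kp\in H^\theta_{00}(\Omega_*).
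\]
Here $H^\theta_{00}=(L^2,H^1_0)_{\theta,2}$ and $H^0_{00}=L^2$. We give $\calD^s$ the topology and the size $\|U\|_{\calD^s}$ of the triple $(\eta,V,D_V^kp)$. Unless $\theta=\frac12$, this is the topology of $H^s\times H^s$, and the conditions say that $D_V^jp|_\Sigma=0$ for $j<s-\frac12$. For $\theta=\frac12$ the last condition is that of Lions and Magenes \cite{LM}.

A \emph{solution of class $H^s$}, $s>5/2$, is a solution of \eqref{eq:main} with $(\eta,V)\in L^\infty([0,T];H^s\times H^s)$. It is then Lipschitz in time with values in $H^{s-1}$, so $V$ and $\partial\Omega$ are $C^1$.

\begin{theorem}\label{thm:main}
Let $s\ge3$ and $U_0\in\calD^s$. There are $T>0$ and a solution $U\in C([0,T];\calD^s)$ of \eqref{eq:main} with $U(0)=U_0$. It is the only solution of class $H^3$ with this datum. The time $T$ depends only on the collar, an upper bound for $\|U_0\|_{H^3\times H^3}$, and a lower bound for $c_0$. On the set of data obeying these two bounds, the solution map is continuous from $\calD^s$ to $C([0,T];\calD^s)$.
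\end{theorem}

\begin{remark}
In \cite{MSW} the initial pressure may vanish at interior points. Local existence for such data also follows. Add a nonnegative test function to $V^0$ so that \eqref{eq:taylor} holds, solve, and subtract the solution of the linear system \eqref{eq:evol} generated by the test function. The latter stays away from the boundary for a short time.
\end{remark}

The exponent $3$ cannot be lowered.

\begin{theorem}\label{thm:ill}
There is a datum which belongs to $\calD^s$ for every $s\in(5/2,3)$, has an $H^3$ boundary, and has the following property. For every $T>0$ and every $s>5/2$, the system \eqref{eq:main} has no solution of class $H^s$ on $[0,T]$ with this datum, whichever reference domain is used.
\end{theorem}

\begin{remark}
In this example the fluid is initially at rest, and the datum is smooth except at one boundary point. Only the pressure fails to be in $H^3$. Both theorems concern the model \eqref{eq:main}. We make no claim about vorticity, other equations of state, or the Newtonian limit.
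\end{remark}

\subsection{Earlier works}
Besides \cite{MSW}, relativistic fluids with a free boundary on a fixed background were studied by Trakhinin \cite{Tr}, Ginsberg \cite{Gi}, Oliynyk \cite{Ol}, and Ginsberg and Lindblad \cite{GL}. The last of these treats $H^r$ data with $r\ge10$. The coupling to Einstein's equations is treated in \cite{MS,HHM}. None of these works aims at low regularity.

The closest result concerns Newtonian compressible liquids. Luo and Zhang \cite{LZ} recently proved Hadamard well-posedness, allowing vorticity, when the velocity and the boundary are in $H^s$, the enthalpy is in $H^{s+1/2}$, and the divergence is in $H^{s-1/2}$, with $s>3$. Their sound waves thus have more than $7/2$ derivatives, which gives a pointwise bound for the material derivative of $a$. They do not claim that their threshold is optimal. In Theorem~\ref{thm:main} every unknown has three derivatives, and that pointwise bound is not available. For incompressible fluids, well-posedness holds for all $s>5/2$ \cite{ABZ,WZZZ,IPTT}. Theorem~\ref{thm:ill} shows that this range does not carry over to the hard phase model. We know of no earlier ill-posedness result above $H^{5/2}$ for a liquid satisfying the Taylor sign condition.

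\subsection{Main ideas for well-posedness and ill-posedness}

\subsubsection{A priori estimates}
The fluid carries sound waves, with time frequency comparable to $|\xi|$, and surface waves, with time frequency comparable to $|\xi|^{1/2}$. In \cite{MSW} both are measured by powers of $D_V$. We keep this for the sound waves, through the Dirichlet problem for $D_V^jp$. We measure the surface waves by spatial derivatives of the mean curvature $\kappa$ of $\partial\Omega$ and of $\chi=n\cdot\nabla_nV$. The use of the curvature as an unknown goes back to the incompressible theory; see \cite{SZ}. After a correction of $\kappa$, these satisfy
\begin{equation}\label{eq:model}
D_t\chi\approx-\alpha\kappa,\qquad D_t\kappa\approx\calN\chi,\qquad D_t=D_V/V^0,\quad\alpha=a/V^0,
\end{equation}
where $\calN$ is a positive elliptic operator of order one.

The usual energy for \eqref{eq:model} requires $D_t\alpha\in L^1_tL^\infty$. For $H^3$ solutions the trace theorem gives only $D_t\alpha\in L^\infty_tH^{1/2}$. A multiplier identity of the kind used in \cite{LLT} and \cite[Lemma 2.4]{MSW} improves this to $L^2_tH^1$, which still misses $L^\infty$ on a surface. We close the gap with the corrected energy that Tarama \cite{Ta} introduced for wave equations with Zygmund coefficients; see also \cite{CDFM}.

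\subsubsection{Ill-posedness}
We focus a standing sound wave of frequency $2\lambda$ at a boundary point. It makes $a$ oscillate there with amplitude comparable to $\Lambda/\lambda$, and its $H^s$ norm is $O(\Lambda\lambda^{s-3})$. For surface waves of wave number $\lambda^2$, the system \eqref{eq:model} becomes a resonant Mathieu equation with growth $e^{\Lambda t/2}$. We take $\Lambda=(\log\lambda)^2$. This is the mechanism of Faraday waves \cite{BU} and of the counterexamples in \cite{CDS}, except that here the fluid produces the oscillating coefficient itself. We compare true solutions with an accurate approximate one, in the spirit of \cite{Gr}, and superpose infinitely many such perturbations, as in \cite{BL}.

\subsection{Notation and conventions}
The symbol $\nabla$ denotes Cartesian spacetime derivatives, and a dot between spacetime vectors denotes the Minkowski product. The symbol $\partial$ denotes coordinate derivatives on $\Omega_*$ or $\Sigma$. They are spatial unless a subscript $t$ appears. We put $\Theta_{\mu\nu}=\nabla_\mu V_\nu$. All tensors $\nabla^jV$ are symmetric and trace free, and their components solve $\Box u=0$. The operators $P_\lambda$, with $\lambda\ge1$ dyadic, are Littlewood--Paley projections. We write $T_f$ for Bony's paraproduct, normalized by $T_1=\mathrm{Id}$; see \cite{BCD}. These operators are applied in charts, after a fixed Sobolev extension from $\Omega_*$ when needed.

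\section{A Priori Estimates}\label{sec:apriori}

Fractional regularity and continuous dependence will both follow from estimates in the norms
\[
\|u\|_{r,R}=\inf\{R\|u_0\|_{H^r}+\|u_1\|_{H^{r+1}}:u=u_0+u_1\},\qquad R\ge1 .
\]
On $\bbR^d$ this is equivalent to $\|\langle\xi\rangle^r\min(\langle\xi\rangle,R)\hat u\|_{L^2}$. A linear map which is bounded at two consecutive Sobolev levels is bounded in these norms, uniformly in $R$. Define $\|u\|^\circ_{0,R}$ in the same way from $L^2(\Omega_*)$ and $H^1_0(\Omega_*)$. For an integer $k\ge3$ put
\[
N_{k,R}=1+\|\eta\|_{k,R}+\|V\|_{k,R}+\|D_V^kp\|^\circ_{0,R}.
\]
By the definition of real interpolation, with $R$ dyadic,
\begin{equation}\label{eq:sumR}
1+\|U\|_{\calD^{k+\theta}}^2\simeq\sum_RR^{2\theta-2}N_{k,R}^2,\qquad 0<\theta<1 .
\end{equation}
This section proves the following estimate.

\begin{proposition}\label{prop:apriori}
Let $U$ be a solution of class $H^{\max(k,6)}$ on $[0,T]$. Suppose that for some $M,C_1\ge1$ it satisfies \eqref{eq:taylor} with $c_0=1/M$, and that
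\begin{equation}\label{eq:boot}
\|U\|_{H^{11/4}\times H^{11/4}}\le M,\qquad N_{3,1}\le C_1,\qquad T\le C_1^{-4}.
\end{equation}
Then for all $R\ge1$ and $t\in[0,T]$,
\begin{align}
N_{3,R}(t)&\le C\big(N_{3,R}(0)+R^{3/4}\big),\label{eq:ap1}\\
N_{k,R}(t)&\le CN_{k,R}(0)\exp\Big(C\int_0^t\|\eta\|_{C^2}\ud t'\Big).\label{eq:ap2}
\end{align}
The constant $C$ depends on $M$, $k$ and the collar, but not on $C_1$ or $R$.
\end{proposition}

Throughout the section we assume these hypotheses and write $N=N_{k,R}$. Implicit constants have the same dependence as $C$. We write $o(N)$ for a quantity bounded by $\ep N+C_\ep$ for every $\ep>0$.

\subsection{General identities and estimates}
We say that $u\in\calO(j)$ if
\[
\|u\|_{H^{11/4-j}}\lesssim1\qquad\text{and}\qquad\|u\|_{k-j,R}\lesssim N .
\]
Coefficients on $\bbR^2$ are also allowed an additive constant. Every statement of this kind below holds for $(k,R)=(3,1)$ as well, and so gives $\|u\|_{H^{3-j}}\lesssim C_1$. If $u\in\calO(j')$ with $j'<j$, then $\|u\|_{k-j,R}=o(N)$. Taking a trace maps $\calO(j)$ to $\calO(j+\frac12)$ for $j\le2$. In dimension $d$, Moser's estimate shows that smooth functions preserve $\calO(j)$ when $j<\frac{11}4-\frac d2$.

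\begin{lemma}\label{lem:prod}
\emph{(a)} Let $f\in\calO(i)$ and $u\in\calO(j)$ on $\bbR^d$, with $i+j<\frac{11}2$. If $l\ge i$ and $l>i+j+\frac d2-\frac{11}4$, then $(f-T_f)u\in\calO(l)$. If also $l\ge j$, then $fu\in\calO(l)$.

\emph{(b)} Let $f\in\calO(1)$ and $u\in\calO(j)$ on $\bbR^2$, and let $\mathsf m$ be a Fourier multiplier of order $r$. If $j$ and $j+r$ lie in $[\frac32,3]$, then $[\mathsf m,f]u\in\calO(j+r-\frac12)$.

In both parts $u$ may take values in a Hilbert space, and $\mathsf m$ in its dual.
\end{lemma}
\begin{proof}
Bernstein's inequality gives $\|P_{\le\lambda}u\|_{L^\infty}\lesssim\lambda^{l-i}$ and
\[
\|P_\mu(P_\lambda f\,P_{\lambda'}u)\|_{L^2}\lesssim\mu^{d/2}\lambda^{j-11/4}\|P_\lambda f\|_{L^2},\qquad\lambda\sim\lambda'\gtrsim\mu .
\]
Summing gives the first claim in (a). The term $T_fu$ is estimated like $T_uf$. In (b), $[\mathsf m,T_f]$ has order $r-\frac12$ because $\|f\|_{C^{3/4}}\lesssim1$. Part (a) applies to $(f-T_f)u$ and to $(f-T_f)\mathsf mu$.
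\end{proof}

On the boundary, in the coordinates $(t,y)$, we have
\[
D_t=D_V/V^0=\partial_t+W\cdot\partial_y,\qquad D_t\eta=W^z ,
\]
where $W,W^z\in\calO(\frac12)$ are the collar components of $V/V^0$. In particular $W$ is Lipschitz. Differentiating, and using \eqref{eq:evol} and Lemma~\ref{lem:prod}, we obtain
\begin{equation}\label{eq:classes}
\begin{aligned}
&\Theta\in\calO(1),\qquad\partial_t\Theta,\ \nabla\Theta\in\calO(2)&&\text{on }\Omega_*,\\
&\partial_{t,y}^j\eta\in\calO(j)\ \ (j\le3),\qquad D_t\partial_{t,y}\eta,\ \Theta,\ a\in\calO(\tfrac32),\qquad\partial_{t,y}a\in\calO(\tfrac52)&&\text{on }\Sigma .
\end{aligned}
\end{equation}
The boundary is uniformly timelike, since $V$ is a bounded unit timelike vector tangent to it. Thus $n$ is a smooth function of $(y,\eta,\partial_{t,y}\eta)$, and $a\simeq1$ by \eqref{eq:taylor}.

We extend functions on $\Sigma$ to the collar independently of $z$. Let $\calP_j$ consist of the finite sums of products $\partial^{j_1}f_1\cdots\partial^{j_q}f_q$ on $\Omega_*$ with $\sum j_i\le j$. Here each $f_i$ is either a component of $\Theta$, or a smooth function of the position, $\eta$, $\partial_{t,y}\eta$ and $V$. Thus $f_i\in\calO(1)$ and $\partial_tf_i\in\calO(2)$. By the chain rule and \eqref{eq:evol}, $\nabla^j\Theta\in\calP_j$.

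\begin{lemma}\label{lem:multi}
Let $F\in\calP_j$ with $1\le j\le k-1$. Then
\[
\|F\|_{k-1-j,R}\lesssim\sum_{j_i=j}\|f_i\|_{k-1,R}+o(N)\lesssim N .
\]
If $j=k-1$, then $F=F_0+F_1$ with $R\|F_0\|_{L^2}+\|F_1\|_{H^1}+\|\partial_tF_1\|_{L^2}\lesssim N$.
\end{lemma}
\begin{proof}
Extend the factors to $\bbR^3$ and decompose them dyadically. Put the factor $f_i$ with the highest frequency $\lambda$ in $L^2$ and the others in $L^\infty$. All factors are bounded in $C^{1/4}$. Hence this part of the product is $O(\lambda^{j-1/4}\|P_\lambda f_i\|_{L^2})$ in $L^2$, unless $j_i=j$ and all other frequencies are much lower than $\lambda$. Its frequency is $O(\lambda)$, and the weight $\langle\xi\rangle^{k-1-j}\min(\langle\xi\rangle,R)$ is nondecreasing. These parts therefore sum to $o(N)$. The excluded parts are paraproducts with bounded coefficients.

For the last claim, define $F_1$ by replacing each $f_i$ with $P_{\le R}f_i$. Apply the same argument to $F_0$, where the highest frequency is $\gtrsim R$, and to the first derivatives of $F_1$, where it is $\lesssim R$. A time derivative counts as one spatial derivative because $\partial_tf_i\in\calO(2)$.
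\end{proof}

We shall use operators $\Op(\mathsf s)$ on $\bbR^2$ whose symbols have the form $\mathsf s(q(t,y),\xi)$. Here $\mathsf s$ is a smooth family of symbols of order $r$, and $q\in\calO(1)$ takes values in a compact set. Expanding $\mathsf s$ in a Fourier series in $q$, after a cutoff, gives
\begin{equation}\label{eq:series}
\Op(\mathsf s)=\sum_jc_j(q)\,\mathsf m_j .
\end{equation}
The $c_j$ are exponentials, and the $\mathsf m_j$ are Fourier multipliers of order $r$ with rapidly decreasing seminorms. Lemma~\ref{lem:prod} can therefore be applied term by term.

Finally, for any vectorfield $Q$ we have the multiplier identity
\begin{equation}\label{eq:mult}
\nabla_\mu\big(Qu\,\nabla^\mu u-\tfrac12Q^\mu\,\nabla u\cdot\nabla u\big)=Qu\,\Box u+O(|\nabla Q||\nabla u|^2).
\end{equation}

\subsection{Estimates for the pressure}
From $\nabla p=-D_VV$ we get
\begin{equation}\label{eq:p}
\Box p=-\tr\Theta^2,\qquad D_V\Theta=-\nabla^2p-\Theta^2 .
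\end{equation}

\begin{lemma}\label{lem:sound}
We have $\|\nabla D_V^{k-1}p(t)\|_{0,R}+\|D_V^kp(t)\|_{0,R}^\circ\lesssim N(0)+\int_0^tN\ud t'$.
\end{lemma}
\begin{proof}
The function $u=D_V^{k-1}p$ vanishes on $\partial\Omega$. It is a polynomial in the free waves $\nabla^jV$, with $k-1$ derivatives in each term. Each term of $\Box u$ thus has $k+1$ derivatives spread over at least two factors. So $\Box u\in\calP_{k-1}$, and we split it as $F_0+F_1$ by Lemma~\ref{lem:multi}. We also split
\[
(u,D_Vu)(0)=(f_0,g_0)+(f_1,g_1),\qquad R\|(f_0,g_0)\|_{H^1_0\times L^2}+\|(f_1,g_1)\|_{(H^2\cap H^1_0)\times H^1_0}\lesssim N(0).
\]
For $D_Vu$ this is the definition of $N$. For $u$ it follows from $\|u\|_{1,R}\lesssim N$, after subtracting from each piece the harmonic extension of its trace.

Let $u_i$ solve $\Box u_i=F_i$ with these data and zero boundary values. The flow of $V/V^0$ turns this into a classical Dirichlet problem on a cylinder, with $C^3$ coefficients. By uniqueness of finite energy solutions, $u=u_0+u_1$. The identity \eqref{eq:mult} with $Q=V$ gives
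\[
\|\nabla u_i(t)\|_{L^2}\lesssim\|\nabla u_i(0)\|_{L^2}+\int_0^t\|F_i\|_{L^2}\ud t' .
\]
The same inequality applies to $D_Vu_1$, which vanishes on $\partial\Omega$ and solves $\Box D_Vu_1=D_VF_1+2\Theta^{\mu\nu}\nabla_\mu\nabla_\nu u_1$.

Modulo derivatives of $D_Vu_1$ and first order terms, $\Box u_1$ equals $(\delta^{ij}-V^iV^j/(V^0)^2)\nabla_i\nabla_ju_1$; compare \cite[Lemma 2.6]{MSW}. On $\Omega_*$ this is a uniformly elliptic operator with leading coefficients bounded in $C^{1/4}$ and first order coefficients bounded in $L^4$. Hence
\[
\|\nabla^2u_1\|_{L^2}\lesssim\|\nabla D_Vu_1\|_{L^2}+\|\nabla u_1\|_{L^2}+\|F_1\|_{L^2}.
\]
Gronwall's inequality now bounds $R\|\nabla u_0\|_{L^2}+\|\nabla u_1\|_{H^1}+\|D_Vu_1\|_{H^1_0}$ by a multiple of $N(0)+\int_0^tN$.
\end{proof}

The next lemma gains half a derivative over the trace theorem.

\begin{lemma}\label{lem:hidden}
With $\alpha=a/V^0$,
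\[
\int_0^T\big(\|\nabla^3p\|_{L^2(\Sigma)}^2+\|\partial_{t,y}^2\alpha\|_{L^2(\Sigma)}^2+\|\partial_zD_Vp\|_{H^1(\Sigma)}^2\big)\ud t\lesssim C_1^2 .
\]
\end{lemma}
\begin{proof}
Let $x(t,y)$ be the parametrization of $\partial\Omega$. By \eqref{eq:classes} and Lemma~\ref{lem:prod}(a), the function
\[
G=1+|\partial_{t,y}^3x|+(1+|\partial^2_{t,y}x|)(1+|\nabla\Theta|)
\]
satisfies $\|G\|_{L^2(\Sigma)}\lesssim C_1$. Fix a point of $\partial\Omega$ and a constant orthonormal frame $e_0,\dots,e_3$ with $e_0=V$ and $e_3=n$ at that point. The normal is H\"older continuous in $(t,y)$, with bounds depending on $M$. Let $\zeta$ be a spacetime cutoff on whose support $|n-e_3|\le\delta$. Denote the frame components of $\nabla^3p$ by $p_{\mu\nu\lambda}$, and let $i,j,l\in\{0,1,2\}$.

Differentiating $p(x(t,y))=0$ three times gives
\[
|p_{ijl}|\lesssim\delta|\nabla^3p|+G .
\]
Next apply \eqref{eq:mult} with $Q=\zeta^2e_3$ to $u=e_ie_jp$. Both $\nabla u$ and $\Box u$ lie in $\calP_2$, so their $L^2(\Omega_t)$ norms are $O(C_1)$. The flux through $\partial\Omega$ is
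\[
\tfrac12\zeta^2\big(p_{3ij}^2+p_{0ij}^2-p_{1ij}^2-p_{2ij}^2\big)+O(\delta\zeta^2|\nabla^3p|^2).
\]
Therefore
\[
\int_{\partial\Omega}\zeta^2p_{3ij}^2\lesssim\delta\int_{\partial\Omega}\zeta^2|\nabla^3p|^2+C_\delta C_1^2 .
\]
Finally, \eqref{eq:p} gives $p_{33\mu}=p_{00\mu}-p_{11\mu}-p_{22\mu}+O(G)$. All components are now estimated. We fix a small $\delta$, absorb, and sum over a finite cover. The other two bounds follow, because $\alpha=-n\cdot\nabla p/V^0$ and the derivatives in question are $O(|\nabla^3p|+G)$.
\end{proof}

\subsection{The boundary equations}
Let $\Pi=m-n\otimes n$ and
\[
\kappa=\Pi^{\mu\nu}\nabla_\mu n_\nu\in\calO(2),\qquad\chi=\Theta(n,n)\in\calO(\tfrac32).
\]
In a chart of $\Sigma$, and in the coordinates $(t,y,z)$ given by $\Phi_\eta$, write
\[
n=n^z\partial_*+n^tD_t,\qquad\partial_*=\partial_z+B\cdot\partial_y,\qquad n^z\simeq1 .
\]
Let $\gamma^{ij}\xi_i\xi_j$ be the squared length, in the induced metric of $\partial\Omega$, of the covector $\xi\cdot\mathrm dy-(W\cdot\xi)\,\mathrm dt$. This covector annihilates $V$, so $\gamma$ is uniformly positive definite. The coefficients $n^z,n^t,B,\gamma,V^0$ lie in $\calO(1)$. By \eqref{eq:classes}, their $D_t$ derivatives lie in $\calO(\frac32)\subset L^\infty$.

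Fix a cutoff $\zeta(y)$ in the chart. Outside a neighborhood of its support, interpolate these coefficients and $\alpha$ linearly with constants, keeping their positivity. Cut off $W$ further out. This defines all of them on $\bbR^2$ with the same bounds. Set
\[
\calN=\Op\big((1+\gamma^{ij}\xi_i\xi_j)^{1/2}/V^0\big).
\]

\begin{lemma}\label{lem:surface}
There is $\rho\in\calO(\frac32)$, independent of $k$ and $R$, such that $X=\zeta\chi$ and $Y=\zeta\kappa-\rho$ satisfy
\begin{gather}
D_tX+\alpha Y\in\calO(\tfrac32),\qquad D_tY-\calN X\in\calO(2),\label{eq:XY}\\
n^zY+\gamma^{ij}\partial_i\partial_j(\zeta\eta)\in\calO(\tfrac32).\label{eq:Yeta}
\end{gather}
\end{lemma}
\begin{proof}
\textbf{Step 1: Geometric identities.} Differentiate $V\cdot n=0$ along $\partial\Omega$. The symmetry of the second fundamental form gives $D_Vn=-\Pi\Theta n$. Since $\nabla p=-an$, we also have $\nabla^2p(n,n)=\Box p+a\kappa$. Using \eqref{eq:p} and the fact that $\nabla\Theta$ is symmetric and trace free, we find
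\begin{equation}\label{eq:geom}
\begin{aligned}
D_V\chi&=-a\kappa+\Theta*\Theta,\\
D_V\kappa&=-\Pi^{\mu\nu}n^\lambda\nabla_\mu\Theta_{\nu\lambda}+\Theta*\partial_{t,y}n=n^\mu n^\nu\nabla_n\Theta_{\mu\nu}+\Theta*\partial_{t,y}n .
\end{aligned}
\end{equation}
The stars denote bilinear expressions with coefficients in $\calO(1)$. By Lemma~\ref{lem:prod}, $\Theta*\Theta\in\calO(\frac32)$ and $\Theta*\partial_{t,y}n\in\calO(2)$. This gives the first part of \eqref{eq:XY} for any $\rho\in\calO(\frac32)$.

Modulo $\calO(1)$, the function $-n^z\kappa$ is the trace of $\partial^2_{t,y}\eta$ in the induced metric. Substituting $\partial_t=D_t-W\cdot\partial_y$ and using \eqref{eq:classes} gives \eqref{eq:Yeta}.

\textbf{Step 2: The normal derivative.} Let $w$ be $\zeta\Theta_{\mu\nu}$, cut off to $-1<z\le0$. We claim that at $z=0$
\begin{equation}\label{eq:DN}
\partial_*w=\Op(\ell)w+D_t\rho'+\calO(2),\qquad\rho'\in\calO(\tfrac32),\qquad\ell=(1+\gamma^{ij}\xi_i\xi_j)^{1/2}/n^z .
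\end{equation}
Write $\calO_z(j)$ for the class $\calO(j)$ of functions of $y$ with values in $L^2(z<0)$. Then $w\in\calO_z(1)$, while $\Box w$ and the first derivatives of $w$ are in $\calO_z(2)$.

In the coordinates $(t,y,z)$ the inverse metric is a smooth function of $(y,z+\eta,\partial_{t,y}\eta)$. At $z=0$ it equals $n\otimes n+\Pi$. Moving a coefficient past one derivative in the equation for $w$ produces a term in $\calO(2)\cdot\calO_z(2)\subset\calO_z(\frac52)$. We freeze the metric at $z=0$ and substitute $\partial_t=D_t-W\cdot\partial_y$. The result is
\begin{equation}\label{eq:w}
\partial_*^2w+(n^z)^{-2}\gamma^{ij}\partial_i\partial_jw=D_tG+\partial_{y,z}(zG')+G'',\qquad G,G'\in\calO_z(2),\quad G''\in\calO_z(\tfrac52).
\end{equation}
Define
\[
K_rf=\int_{-\infty}^0\Op\big(\ell^re^{z(\ell+iB\cdot\xi)}\big)f(\cdot,z)\ud z .
\]
As a function with values in $L^2(z<0)$, this symbol has order $r-\frac12$. Integrate by parts in $z$, and commute $B$ and $\gamma$ by means of \eqref{eq:series} and Lemma~\ref{lem:prod}(b). This yields
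\begin{gather*}
K_r\partial_*f=\Op(\ell^r)f|_{z=0}-K_{r+1}f+\calO(2)\qquad\text{for }(r,f)=(0,\partial_*w),\ (1,w),\\
K_0\big((n^z)^{-2}\gamma^{ij}\partial_i\partial_jw\big)=-K_2w+\calO(2).
\end{gather*}
Hence $K_0$ maps the left side of \eqref{eq:w} to $(\partial_*w-\Op(\ell)w)|_{z=0}+\calO(2)$.

On the right side, $K_0G''\in\calO(2)$. The operator $K_0\partial_{y,z}(z\,\cdot)$ has order $-\frac12$, so it maps $G'$ to $\calO(\frac32)$. Finally $\rho'=K_0G\in\calO(\frac32)$, and
\[
D_t\rho'-K_0D_tG=\sum_j\big((D_tc_j)\,\mathsf m_jG+c_j[W,\mathsf m_j]\cdot\partial_yG\big)\in\calO(2).
\]
This proves \eqref{eq:DN}.

\textbf{Step 3: Conclusion.} By \eqref{eq:DN}, $\nabla_nw=V^0\calN w+D_t(n^z\rho'+n^tw)+\calO(2)$. Contract with $n^\mu n^\nu/V^0$ and move this factor inside $D_t$, at the cost of $\calO(2)$. By Lemma~\ref{lem:prod}(b), $[\calN,n^\mu n^\nu]w\in\calO(2)$. Thus \eqref{eq:geom} gives $D_t(\zeta\kappa)=\calN X+D_t\rho+\calO(2)$ with $\rho\in\calO(\frac32)$.
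\end{proof}

\subsection{Sobolev estimates}
Summing over a fixed partition of unity $\{\zeta\}$ on $\Sigma$, define
\[
\calE=\|\nabla D_V^{k-1}p\|_{0,R}+\|D_V^kp\|^\circ_{0,R}+\sum_\zeta\big(\|X\|_{k-3/2,R}+\|Y\|_{k-2,R}\big).
\]

\begin{lemma}\label{lem:coercive}
We have $N\lesssim1+\calE$.
\end{lemma}
\begin{proof}
Write $\calE'$ for a bound of the form $1+\calE+o(N)$. It suffices to prove $N\lesssim\calE'$. By Lemma~\ref{lem:prod}(a), the products in \eqref{eq:Yeta} may be replaced by paraproducts. The ellipticity of $\gamma$ then gives $\|\eta\|_{k,R}\lesssim\calE'$. Hence every smooth function $f$ of the position, $\eta$, $\partial_{t,y}\eta$ and $V$ satisfies $\|f\|_{k-1,R}\lesssim\calE'$. Call $F\in\calP_j$ \emph{negligible} if no term has all $j$ derivatives on one component of $\Theta$. By Lemma~\ref{lem:multi}, such an $F$ satisfies $\|F\|_{k-1-j,R}\lesssim\calE'$.

Let $S=\nabla^{k-1}V\in\calP_{k-2}$, a tensor of rank $k$. By the chain rule, $\|V\|_{k,R}\lesssim\|\nabla S\|_{0,R}+\calE'$. It remains to estimate $\nabla S$. Modulo negligible terms,
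\begin{equation}\label{eq:top}
\nabla_\mu D_V^{k-1}p=-(\nabla_\mu S)(V,\dots,V).
\end{equation}
Apply $\partial_y^{k-i}$ to the boundary condition $D_V^{i-1}p=0$, and apply $\partial_y^{k-2}$ to $\chi$. Modulo traces of negligible elements of $\calP_{k-2}$, we obtain on $\Sigma$
\begin{equation}\label{eq:bc}
S(\underbrace{V,\dots,V}_{i},\partial_yx,\dots,\partial_yx)=0\quad(1\le i\le k),\qquad S(n,n,\partial_yx,\dots,\partial_yx)=\partial_y^{k-2}\chi .
\end{equation}

Fix a point $x_0\in\partial\Omega_t$ and a constant frame $e_0,\dots,e_3$ as in Lemma~\ref{lem:hidden}. Let $\varphi$ be a cutoff to the ball of radius $r$ about $x_0$. For $f\in\calO(1)$, the function $f-f(x_0)$, cut off at scale $r$, is $O(r^{1/4})$ in $L^\infty\cap W^{1,3}$. As a multiplier on $L^2$ and $H^1$, and hence for $\|\cdot\|_{0,R}$, it has norm $O(r^{1/4})$. We may therefore freeze all coefficients at $x_0$. Terms in which a derivative falls on a coefficient or on $\varphi$ are negligible.

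Let $\calS_i$ be the sum of the norms $\|\cdot\|_{0,R}$ of those frame components of $\varphi\nabla S$ which have at least $i$ indices equal to $0$. By \eqref{eq:top}, $\calS_k\lesssim r^{1/4}\calS_0+C_r\calE'$. We claim that
\begin{equation}\label{eq:descent}
\calS_i\lesssim\calS_{i+1}+r^{1/4}\calS_0+C_r\calE',\qquad0\le i<k .
\end{equation}

For $b=1,2,3$ let $\tilde e_b=e_b-c_be_0$ be tangent to the time slice. At $x_0$ the vectors $\tilde e_1,\tilde e_2$ are tangent to $\partial\Omega_t$. After a linear change of the coordinates $(y,z)$, the frozen $\tilde e_b$ are the coordinate fields of a half space. Let $I$ be a list of $k-1$ frame indices with exactly $i$ zeros, and put $Z^I=(\varphi S_{bI})_{b=1,2,3}$. Since $\nabla S$ is symmetric and trace free, $\|\dv Z^I\|_{0,R}+\|\curl Z^I\|_{0,R}$ is bounded by the right side of \eqref{eq:descent}. We use the half space estimate
\[
\|Z\|_{1,R}\lesssim\|\dv Z\|_{0,R}+\|\curl Z\|_{0,R}+\|Z\|_{0,R}+\|Z^\flat\|_{1/2,R},
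\]
where $Z^\flat$ is either the normal or the tangential trace. To see it, subtract an extension of $Z^\flat$. Then $Z$ is recovered from $Z$, $\dv Z$ and $\curl Z$ by the weak Dirichlet and Neumann problems for $1-\Delta$. Their solution operators are bounded at both Sobolev levels.

If $i\ge1$ and $I$ contains no $3$, the tangential trace of $Z^I$ is controlled by the first relation in \eqref{eq:bc}. If $i=0$ and $I$ contains exactly one $3$, the normal trace is controlled by the second. In both cases, replacing $\tilde e_b$ by $e_b$ produces only components with more zeros. If $i=0$ and $I$ contains no $3$, the normal component of $Z^I$ is a component of a field just estimated. In the remaining cases we induct on the number of indices equal to $3$. Indeed, the tangential components of $Z^I$ are components of fields $Z^{I'}$ for which $I'$ has one $3$ fewer. This proves \eqref{eq:descent}.

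For small $r$ we conclude that $\calS_0\lesssim\calE'$. Near an interior point we take $e_0=V/\sigma$ and argue in the same way, without boundary conditions. A finite cover completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori}}
It remains to estimate $X$ and $Y$. Let
\[
b(t)=C_1^2+\|\partial^2_{t,y}\alpha(t)\|_{L^2},
\]
summed over the charts. By Lemma~\ref{lem:hidden} and \eqref{eq:boot},
\begin{equation}\label{eq:b}
\int_0^Tb\ud t\lesssim C_1^2T+C_1T^{1/2}\lesssim C_1^{-1}.
\end{equation}

\textbf{Step 1: Frequency localization.} Frequencies below a large $\lambda_0(M)$ contribute $O(1)$ to $\calE$. For $\lambda\ge\lambda_0$ put $X_\lambda=P_\lambda X$, $Y_\lambda=P_\lambda Y$, and
\[
\omega=(P_{\le\sqrt\lambda}\,\alpha)^{1/2},\qquad\beta=-D_t(\omega^{-1})=\omega^{-2}D_t\omega .
\]
By \eqref{eq:classes} and Bernstein's inequality on $\bbR^2$, we have $\omega\simeq1$ and
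\begin{equation}\label{eq:omega}
\begin{gathered}
\|\omega\|_{C^{1/4}}\lesssim1,\qquad\|\omega\|_{C^{1/2}}+\|\alpha\|_{C^{1/2}}\lesssim C_1,\qquad|\alpha-\omega^2|\lesssim b\lambda^{-1/2},\\
|\partial_{t,y}\omega|\lesssim\min(\lambda^{3/8},C_1\lambda^{1/4}),\qquad|D_t\beta|\lesssim b\lambda^{1/2}.
\end{gathered}
\end{equation}
Let $\calN_\lambda=\calN\tilde P_\lambda$, where $\tilde P_\lambda$ is a slightly wider projection with $\tilde P_\lambda P_\lambda=P_\lambda$. Applying $P_\lambda$ to \eqref{eq:XY} gives
\[
D_tX_\lambda=-\omega^2Y_\lambda+F_\lambda,\qquad D_tY_\lambda=\calN_\lambda X_\lambda+G_\lambda .
\]
With $w_\lambda=\lambda^{k-2}\min(\lambda,R)$, we claim that
\begin{equation}\label{eq:FG}
\Big(\sum_\lambda w_\lambda^2\big(\lambda\|F_\lambda\|_{L^2}^2+\|G_\lambda\|_{L^2}^2\big)\Big)^{1/2}\lesssim bN+\|(\alpha-T_\alpha)Y\|_{k-3/2,R}.
\end{equation}
Indeed, $[P_\lambda,T_W]\partial_y$ has order zero because $W$ is Lipschitz. By Lemma~\ref{lem:prod}(a), $(W-T_W)\partial_y$ preserves $\calO(\frac32)$ and $\calO(2)$. The commutator $[P_\lambda,\calN]$ gains half a derivative, by \eqref{eq:series} and the proof of Lemma~\ref{lem:prod}(b). Finally, \eqref{eq:omega} gives
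\[
\|P_\lambda T_\alpha Y-\omega^2Y_\lambda\|_{L^2}\lesssim b\lambda^{-1/2}\sum_{\mu\sim\lambda}\|P_\mu Y\|_{L^2}.
\]

\textbf{Step 2: The corrected energy.} With the $L^2(\bbR^2)$ pairing, let
\[
E_\lambda=\ip{\omega Y_\lambda}{Y_\lambda}+\ip{\omega^{-1}\calN_\lambda X_\lambda}{X_\lambda}+\ip{\beta Y_\lambda}{X_\lambda}.
\]
G\aa rding's inequality for $C^{1/4}$ coefficients and the bound $|\beta|\lesssim\lambda^{3/8}$ give $E_\lambda\simeq\|Y_\lambda\|_{L^2}^2+\lambda\|X_\lambda\|_{L^2}^2$. The symbol of $\calN$ is real, its coefficients have bounded $D_t$ derivatives, and $W$ is Lipschitz. Thus \eqref{eq:series} and the usual kernel bounds give, in operator norm on $L^2$,
\[
\|\omega^{-1}\calN_\lambda-(\omega^{-1}\calN_\lambda)^*\|\lesssim C_1\lambda^{1/2},\qquad\|[D_t,\calN_\lambda]\|\lesssim\lambda .
\]
Up to errors bounded by the right side of \eqref{eq:El} below, the time derivatives of the three terms of $E_\lambda$ are
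\begin{align*}
&\ip{\omega^2\beta Y_\lambda}{Y_\lambda}+2\ip{\omega Y_\lambda}{\calN_\lambda X_\lambda},\\
-{}&\ip{\beta\calN_\lambda X_\lambda}{X_\lambda}-2\ip{\omega Y_\lambda}{\calN_\lambda X_\lambda},\\
&\ip{\beta\calN_\lambda X_\lambda}{X_\lambda}-\ip{\omega^2\beta Y_\lambda}{Y_\lambda}.
\end{align*}
One of the errors is $\ip{(D_t\beta)Y_\lambda}{X_\lambda}$, which is $O(bE_\lambda)$ by \eqref{eq:omega}. The three lines sum to zero, so
\begin{equation}\label{eq:El}
\frac{\mathrm d}{\mathrm dt}E_\lambda\lesssim bE_\lambda+E_\lambda^{1/2}\big(\lambda^{1/2}\|F_\lambda\|_{L^2}+\|G_\lambda\|_{L^2}\big).
\end{equation}

\textbf{Step 3: Summation.} Sum \eqref{eq:El} with the weights $w_\lambda^2$. By \eqref{eq:FG} and Lemmas~\ref{lem:sound} and~\ref{lem:coercive},
\[
N(t)\lesssim N(0)+\int_0^t\Big(bN+\sum_\zeta\|(\alpha-T_\alpha)Y\|_{k-3/2,R}\Big)\ud t' .
\]
For $k=3$ we use $\min(\lambda,R)\le\lambda^{1/4}R^{3/4}$ to get
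\[
\|(\alpha-T_\alpha)Y\|_{3/2,R}\lesssim R^{3/4}\|(\alpha-T_\alpha)Y\|_{H^{7/4}}\lesssim R^{3/4}\,b\,\|Y\|_{H^1}\lesssim R^{3/4}C_1b .
\]
Gronwall's inequality and \eqref{eq:b} give \eqref{eq:ap1}. For general $k$, the same norm is $O(\|Y\|_{L^\infty}N)$. By \eqref{eq:Yeta}, $\|Y\|_{L^\infty}\lesssim1+\|\eta\|_{C^2}$. This gives \eqref{eq:ap2}.\qed

\section{Rough Solutions: Proof of Theorem~\ref{thm:main}}

\subsection{The relative energy}
The next lemma is used for both theorems. It is a relative energy inequality in the sense of Dafermos \cite{Da}. The resulting functional is close to the distances used in \cite{IPTT,LZ}.

\begin{lemma}\label{lem:rel}
Let $(\Omega,V)$ be a $C^1$ solution of \eqref{eq:main}. Let $V'$ be a Lipschitz, future-directed, uniformly timelike vectorfield on an open set. On that set put
\[
p'=-\tfrac12(V'\cdot V'+1),\qquad q=D_{V'}p',\qquad Z=V-V',\qquad\mathcal G=\Omega\,\triangle\,\{p'>0\},
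\]
and
\[
J=\mathbf 1_\Omega\big(\tfrac12(Z\cdot Z)V'-(V'\cdot Z)Z\big)+\mathbf 1_{\mathcal G}|p'|V' .
\]
Then $J$ is future-directed and causal, and $J^0\simeq\mathbf 1_\Omega|Z|^2+\mathbf 1_{\mathcal G}|p'|$. In the sense of distributions,
\[
\nabla_\mu J^\mu\le CJ^0+C\,\mathbf 1_\Omega|Z|\big(|\dv V'|+|dV'|\big)+\mathbf 1_{\mathcal G}\sgn(p')\,q .
\]
The constants depend only on the bounds for $V'$.
\end{lemma}
\begin{proof}
The first two claims are the dominant energy condition for a scalar field. We have $\mathbf 1_{\mathcal G}|p'|=\max(p',0)-\mathbf 1_\Omega p'$, so $J$ jumps only across $\partial\Omega$. There $Z\cdot n=-V'\cdot n$, and the jump of $J\cdot n$ is
\[
(V'\cdot n)\big(\tfrac12Z\cdot Z+V'\cdot Z-p'\big)=-(V'\cdot n)\,p=0 .
\]
In $\Omega$, the divergence of the first part of $J$ is
\[
\tfrac12(\dv V')Z\cdot Z-Z^\mu Z^\nu\nabla_\mu V'_\nu-(\dv Z)V'\cdot Z+V'^\mu Z^\nu(\nabla_\mu Z_\nu-\nabla_\nu Z_\mu).
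\]
Since $\dv Z=-\dv V'$ and $dZ=-dV'$, the inequality follows.
\end{proof}

\subsection{Construction of the solution}
We use the following consequence of \cite[Theorem 1.1 and Remark 1.3]{MSW}. For a sufficiently large even $K\ge12$, every datum in $\calD^{K+2}$ has a local solution of class $H^{K/2}$. Its time of existence is bounded below in terms of the $H^{K+2}$ norm of the datum and $c_0$. Let $\calD^\infty=\bigcap_s\calD^s$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Smooth data.} Let $U_0\in\calD^\infty$. Choose $M$ so that $U_0$ satisfies the hypotheses of Proposition~\ref{prop:apriori} involving $M$ with $M/2$ in its place. Let $C_1=2C(N_{3,1}(0)+1)$, with $C\ge1$ from \eqref{eq:ap1}. Under \eqref{eq:boot} we have $\|\partial_tU\|_{H^2}\lesssim C_1$, and so $\|U(t)-U_0\|_{H^{11/4}}\lesssim C_1t^{1/4}$. Choose $T\le C_1^{-4}$ so small that this strictly improves the conditions involving $M$. For \eqref{eq:taylor} we use $H^{11/4}\subset C^1$ and $p|_\Sigma=0$. The estimate \eqref{eq:ap1} with $R=1$ improves the bound $N_{3,1}\le C_1$. By continuity, the hypotheses of the proposition hold on $[0,T]$ for as long as a solution of class $H^6$ exists.

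Summing \eqref{eq:ap1} by \eqref{eq:sumR} with $\theta=\frac18$ gives
\[
\|\eta(t)\|_{C^2}\lesssim\|\eta(t)\|_{H^{25/8}}\lesssim1+\|U_0\|_{\calD^{25/8}} .
\]
Since $U_0\in\calD^{k+1}$, the quantity $N_{k,R}(0)$ is bounded in $R$. Letting $R\to\infty$ in \eqref{eq:ap2} shows that a solution of class $H^k$, $k\ge6$, is of class $H^{k+1}$. The local solution is therefore smooth, with every norm bounded in terms of the datum. It can be restarted until it reaches the time $T$.

\textbf{Rough data.} Let $U_0\in\calD^s$, with $s=k+\theta$. By Lemma~\ref{lem:density} we can approximate $U_0$ by elements of $\calD^\infty$. We do so in $\calD^{25/8}$ if $\frac{25}8\le s<4$, and in $\calD^k$ otherwise. The smooth solutions exist on a common interval $[0,T]$ with the stated dependence. They are bounded in $H^k$ and Lipschitz in time with values in $H^2$. A subsequence converges, uniformly in time in $H^{r}$ for all $r<k$, to a solution $U$. The quantity $N_{k,R}$ is continuous on $\calD^k$ and lower semicontinuous under this convergence. Hence
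\begin{equation}\label{eq:rough}
N_{k,R}(t)\le C\big(N_{k,R}(0)+R^{3/4}\,\mathbf 1_{\{s<25/8\}}\big),
\end{equation}
where $C$ is uniform for bounded sets of $\calD^s$ with a common $c_0$. By \eqref{eq:sumR}, $U$ is bounded in $\calD^s$. The bound for $\partial_zD_Vp$ in Lemma~\ref{lem:hidden} also passes to the limit.

\textbf{Uniqueness.} Denote the solution just constructed by $(\eta',V')$. Let $(\eta,V)$ be another solution of class $H^3$ with the same datum, and put $h=\eta-\eta'$. We use the coordinates $(y,z)$ of $\Phi_{\eta'}$ and extend $V'$ across $z=0$ by a fixed Sobolev extension. Near $z=0$ we have $p'\simeq-z$. For a short time, $\mathcal G$ is thus the region between $z=0$ and $z=h$, and
\[
\calR(t):=\int J^0\ud x\simeq\|Z\|_{L^2(\Omega_t)}^2+\|h\|_{L^2(\Sigma)}^2 .
\]
Since $\nabla V'$ is bounded in $H^2\subset C^{1/2}$, we have $|\dv V'|+|dV'|\lesssim\max(z,0)^{1/2}$. The corresponding term in Lemma~\ref{lem:rel} therefore contributes $O(\calR)$.

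The function $q$ is bounded in $H^2$ and vanishes at $z=0$. Moreover $q_1=\partial_zq|_{z=0}$ is in $L^2_tH^1(\Sigma)$. Taylor's formula gives $|q|\le|z||q_1|+|z|^{3/2}\|\partial_z^2q\|_{L^2_z}$. Hence, for every $j\ge2$,
\[
\int_{\mathcal G_t}|q|\ud x\lesssim\int_\Sigma|q_1|h^2+\|h\|_{L^5}^{5/2}\lesssim j\|q_1\|_{H^1}\calR^{1-1/j}+\calR .
\]
Here we used $\|q_1\|_{L^j}\lesssim j\|q_1\|_{H^1}$ and $\|h\|_{L^5}\lesssim\|h\|_{L^2}^{4/5}\|h\|_{H^3}^{1/5}$. As in Yudovich's uniqueness argument, integration gives
\[
\calR(t)\le\Big(C\int_0^t(1+\|q_1\|_{H^1})\ud t'\Big)^j,
\]
with $C$ independent of $j$. Letting $j\to\infty$ shows that $\calR=0$ for a short time. The argument can be repeated from any time at which the solutions agree, so they agree on $[0,T]$.

\textbf{Continuity.} Let the data range over a compact subset of $\calD^s$. If $\theta>0$, the tails of the series \eqref{eq:sumR} tend to zero uniformly at $t=0$. If $\theta=0$, then $R^{-1}N_{k,R}(0)\to0$ uniformly as $R\to\infty$. By \eqref{eq:rough}, the same holds uniformly for $t\in[0,T]$. The embeddings $H^{k+1}\subset H^k$ and $H^1_0\subset L^2$ are compact. The triples $(\eta,V,D_V^kp)(t)$ therefore lie in a compact subset of $H^s\times H^s\times H^\theta_{00}$. On this subset, convergence of $(\eta,V)$ in $H^2$ implies convergence in $\calD^s$.

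The solutions are equicontinuous in $H^2$. They thus form a precompact subset of $C([0,T];\calD^s)$. If the data converge, every limit point is a solution with the limiting datum. By uniqueness the whole sequence converges.
\end{proof}

\section{Ill-posedness: Proof of Theorem~\ref{thm:ill}}

In this section $y=(x^1,x^2)$, and $B_r$ is the ball of radius $r$ about $(0,0,1)$. We use data at rest, of the form
\begin{equation}\label{eq:rest}
\Omega_0=\{L<1\},\qquad V=(1/L,0,0,0).
\end{equation}
For such data \eqref{eq:evol} gives $\partial_tp=0$ and $\partial_t^2p=\sigma\Delta\sigma-|\partial_x\sigma|^2$, where $\sigma=1/L$. Hence
\[
D_Vp=0,\qquad D_V^2p=\sigma^2\partial_t^2p-|\partial_xp|^2=-L^{-5}\Delta L .
\]
For $s<3$, the only compatibility condition is therefore $\Delta L=0$ on $\{L=1\}$. Theorem~\ref{thm:ill} will follow from a local statement.

\begin{proposition}\label{prop:inflation}
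Let $\frac52<s<3$ and $0<\ep<r<\frac1{50}$. There are a smooth function $L$ and a time $t_0\in(0,\ep)$ with the following properties.

\emph{(a)} The function $L-x^3$ is supported in $B_{2r}$, and $\|L-x^3\|_{H^{3-\ep}}\le\ep$. The set $\{L=1\}$ is a graph $x^3=1+g(y)$ with $\|g\|_{H^3}\le\ep$, and $\Delta L=0$ on it.

\emph{(b)} Let $(\Omega,V)$ be a $C^1$ solution on $[0,t_0]$ whose datum agrees with \eqref{eq:rest} in $B_r$. Suppose that in the cylinder $\{|y|<r/4,\ |x^3-1|<r/4\}$ the set $\Omega_{t_0}$ is $\{x^3<f(y)\}$, with $|f-1|<r/4$. Then $\|f\|_{H^s(|y|<r/4)}\ge1/\ep$.
\end{proposition}

Fix $0<\delta<\min(\frac1{10},s-\frac52)$. For large $\lambda$ set
\[
\Lambda=(\log\lambda)^2,\qquad t_*=2/\log\lambda,\qquad E(t)=\lambda^{-6-\delta}e^{\Lambda t/2}.
\]
Then $e^{\Lambda t_*/2}=\lambda$, and $E\le\lambda^{-5-\delta}$ on $[0,t_*]$. The notation $\tO(\cdot)$ denotes a bound up to a fixed power of $\log\lambda$.

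\subsection{The approximate solution}
Introduce Rindler coordinates by $t=e^z\sinh\tau$ and $x^3=e^z\cosh\tau$, for $|z|\le\frac1{10}$. Then
\[
e^{2z}\Box=-\partial_\tau^2+\partial_z^2+e^{2z}\Delta_y .
\]
The field $-\nabla\tau$ on $\{z<0\}$ is a uniformly accelerated solution of \eqref{eq:main}, with $L=x^3$ and $a=1$. We look for $V'=-\nabla(\tau+\psi)$ with $\psi$ odd in $\tau$. In the notation of Lemma~\ref{lem:rel},
\begin{equation}\label{eq:pq}
\begin{aligned}
p'&=\tfrac12(e^{-2z}-1)+e^{-2z}\psi_\tau-\tfrac12\nabla\psi\cdot\nabla\psi,\\
q&=e^{-4z}(\psi_{\tau\tau}+\psi_z+2\psi_z\psi_\tau)-e^{-2z}\partial_\tau(\nabla\psi\cdot\nabla\psi)+\tfrac12\nabla\psi\cdot\nabla(\nabla\psi\cdot\nabla\psi).
\end{aligned}
\end{equation}
An exact solution would have $\Box\psi=0$, and $q=0$ on $\{p'=0\}$. We take $\psi=\psi^a+\psi^s$, the sum of a sound wave and a surface wave.

\subsubsection{The sound wave}
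Choose $F(\bar y)=\int e^{i\xi\cdot\bar y}\hat F(\xi)\ud\xi$ on $\bbR^2$ with $F\ge0$, $\hat F\ge0$, $F(0)=1$, and $\hat F$ smooth and supported in a sufficiently small ball about the origin. The square of a function with a nonnegative even transform will do. Note that $F\le1$. Put
\[
(\bar\tau,\bar y,\bar z)=\lambda(\tau,y,z),\qquad\psi^a=\lambda^{-3}\Psi(\bar\tau,\bar y,\bar z),\qquad h=\Lambda F(\bar y)\sin2\bar\tau .
\]

Call a function \emph{admissible} if it is a finite sum $\sum_{j\ge1}g_j(\bar y)\sin2j\bar\tau$ with $\hat g_j\in C^\infty_c(|\xi|<1)$. Given admissible Cauchy data $(\Psi,\Psi_{\bar z})$ at $\bar z=0$, we solve $\Box\psi^a=0$ exactly by the Fourier transform in $\bar y$. Each mode satisfies
\[
u''+(4j^2-e^{2\bar z/\lambda}|\xi|^2)u=0 .
\]
For $|\bar z|\le\lambda/10$ the coefficient is at least $2$ and has derivative $O(\lambda^{-1})$. Thus $u$ and $u'$ are bounded by a constant times their data. It follows that all derivatives of $\Psi$ are bounded in $L^\infty_{\bar y}\cap L^2_{\bar y}$ in terms of the data, uniformly in $\lambda$. For bounded $\bar z$ they also decay rapidly in $\bar y$.

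Let $\Psi_0$ have the data $(0,h)$. We correct it as follows. Denote by $p^a,q^a$ the expressions \eqref{eq:pq} for $\psi^a$. For bounded $\bar z$,
\[
\lambda p^a=-\bar z+\lambda^{-1}(\cdots),\qquad\lambda q^a=\Psi_{\bar\tau\bar\tau}+\lambda^{-1}(\cdots),
\]
where the dots are smooth in $(\lambda^{-1},\bar z)$ and polynomial in the derivatives of $\Psi$. Solve $p^a=0$ for $\bar z$ and expand in $\lambda^{-1}$. If the derivatives of $\Psi$ are $\tO(\langle\bar y\rangle^{-2})$, we obtain
\[
\lambda q^a|_{p^a=0}=\calS(\Psi)+\tO(\lambda^{-5}\langle\bar y\rangle^{-2}),\qquad\calS(\Psi)=\Psi_{\bar\tau\bar\tau}|_{\bar z=0}+\sum_{j=1}^4\lambda^{-j}Q_j .
\]
The $Q_j$ are fixed polynomials, without constant term, in the derivatives of $\Psi$ at $\bar z=0$. If $\Psi$ is odd in $\bar\tau$, then $p^a$ is even and $q^a$ is odd, so each $Q_j$ is odd. Hence $\calS(\Psi)$ is admissible whenever the data of $\Psi$ are admissible with small enough Fourier support.

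We have $\calS(\Psi_0)=\tO(\lambda^{-1})$. Adding to $\Psi$ the solution with data $(-\partial_{\bar\tau}^{-2}\calS(\Psi),0)$ improves the bound for $\calS$ by a factor $\tO(\lambda^{-1})$ in all Schwartz seminorms. We do this four times. The Fourier supports grow by a bounded factor, which the choice of $F$ allows. From now on $\Psi$ is the result. Then $\Psi=\Psi_0+\tO(\lambda^{-1})$ with all derivatives. The set $\{p^a=0\}$ is a graph $z=\zeta^a(\tau,y)=\tO(\lambda^{-3})$, and
\begin{equation}\label{eq:qa}
q^a|_{z=\zeta^a}=\tO(\lambda^{-6}\langle\bar y\rangle^{-2}).
\end{equation}
In any layer $z=\tO(\lambda^{-3})$ we have
\begin{equation}\label{eq:layer}
\lambda^2\psi^a_z=h+\tO(\lambda^{-1}),\qquad\lambda^2\partial_{\tau,y}\psi^a=\tO(\lambda^{-1}),\qquad\partial_zq^a=-4h+\tO(\lambda^{-1}).
\end{equation}
These relations may be differentiated in $\tau$ at the cost of a factor $\lambda$.

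\subsubsection{The surface wave}
Choose $A_*\in C_c^\infty(\{F>1-\delta\})$, nonnegative and not identically zero. With $\partial_1=\partial/\partial\bar y^1$, let $A_{\pm1}(\tau,\bar y)$ solve
\begin{equation}\label{eq:envelope}
(\partial_\tau\mp\tfrac12\partial_1)A_{\pm1}=\pm\tfrac i2\Lambda FA_{\mp1},\qquad A_{\pm1}(0)=\pm A_* .
\end{equation}
Put $A_{\pm3}=-\frac{5\Lambda}{8\lambda}FA_{\pm1}$. By uniqueness, $A_{-j}(\tau)=-A_j(-\tau)$. For $0\le\tau\le2t_*$ the supports stay in $\{F>1-\delta\}$. Since $|F|\le1$, all derivatives of $A_{\pm1}$ are $\tO(e^{\Lambda\tau/2})$.

The functions $u_+=\re A_1$ and $u_-=\re(iA_{-1})$ solve $(\partial_\tau\mp\frac12\partial_1)u_\pm=\frac12\Lambda Fu_\mp$ with data $(A_*,0)$. They therefore remain nonnegative. Integrating the sum of the two equations in $\bar y$ gives
\begin{equation}\label{eq:growth}
\Big|\int A_1\ud\bar y\Big|+\Big|\int A_{-1}\ud\bar y\Big|\gtrsim e^{(1-\delta)\Lambda\tau/2}.
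\end{equation}

With $\varsigma=\lambda^2z$, define
\[
\psi^s=\lambda^{-6-\delta}\varphi_1(\varsigma)\re\sum_{j=\pm1,\pm3}e^{i\lambda^2y^1+ij\lambda\tau+\varsigma}\big(A_j-i\lambda^{-1}\varsigma\,\partial_1A_j+\lambda^{-2}A_j'\big).
\]
The cutoff $\varphi_1$ equals one on $[-\lambda,1]$ and is supported in $[-2\lambda,2]$. The function $A_j'$ is the polynomial in $\varsigma$ which vanishes at $\varsigma=0$ and solves
\[
(\partial_\varsigma^2+2\partial_\varsigma)A_j'=-(2\varsigma\partial_1^2+\Delta_{\bar y}+j^2-2\varsigma)A_j .
\]
Then $\psi^s$ is odd in $\tau$. On its support $\Lambda\tau=\Lambda t+o(1)$ for $0\le t\le t_*$, so
\begin{equation}\label{eq:psis}
\partial_\tau^i\partial_{y,z}^l\psi^s=\tO(E\lambda^{i+2l}e^{\varsigma/2}).
\end{equation}
Conjugated by the exponential, the operator $e^{2z}\Box$ equals
\[
\lambda^4(\partial_\varsigma^2+2\partial_\varsigma)+2i\lambda^3\partial_1+\lambda^2(\Delta_{\bar y}+j^2-2\varsigma)
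\]
up to terms of size $\lambda$ with polynomial growth in $\varsigma$. The three leading orders cancel by construction. Hence $\Box\psi^s=\tO(E\lambda e^{\varsigma/2})$ for $\varsigma\le1$.

\subsubsection{The errors}
The field $V'$ is uniformly Lipschitz and timelike, and $dV'=0$. By \eqref{eq:pq}, $\partial_zp'=-e^{-2z}+\tO(\lambda^{-1})$, and $\{p'=0\}$ is a graph $z=\zeta(\tau,y)=\tO(\lambda^{-3})$. For $1\le\varsigma\le2$ we have $-p'\simeq\lambda^{-2}$ and $\Box\psi^s=\tO(E\lambda^4)=O(\lambda^{-1})$. Therefore
\begin{equation}\label{eq:div}
|\dv V'|\le C\max(-p',0)^{1/2}+e_1,\qquad\|e_1(t)\|_{L^2}=\tO(E/\lambda).
\end{equation}

\begin{lemma}\label{lem:residual}
For $0\le t\le t_*$,
\[
\zeta=\zeta^a+\psi^s_\tau|_{z=0}+\tO(E),\qquad q|_{z=\zeta}=\tO\big((\lambda^{-6}+E)\langle\bar y\rangle^{-2}\big).
\]
\end{lemma}
\begin{proof}
We work in a layer $z=\tO(\lambda^{-3})$. All terms containing $\psi^s$ are supported where $\bar y$ is bounded. By \eqref{eq:pq}, \eqref{eq:psis} and $E\le\lambda^{-5}$, we have $p'-p^a=\psi^s_\tau|_{z=0}+\tO(E)$. This gives the first claim. By \eqref{eq:layer},
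\[
q^a|_{z=\zeta}=q^a|_{z=\zeta^a}-4h\psi^s_\tau|_{z=0}+\tO(E).
\]
Next consider $q-q^a$. The leading terms of $\psi^s_{\tau\tau}+\psi^s_z$ cancel for all $\varsigma$ near $0$. Its $z$ derivative is thus $\tO(E\lambda^3)$, and it may be evaluated at $z=0$ with error $\tO(E)$. By \eqref{eq:layer},
\[
2\partial_\tau(\nabla\psi^a\cdot\nabla\psi^s)=2\partial_\tau(h\psi^s)|_{z=0}+\tO(E).
\]
The other terms are $\tO(E+E^2\lambda^5)=\tO(E)$, because $\nabla\psi=\tO(\lambda^{-2})$ and $\nabla^2\psi^a=\tO(\lambda^{-1})$. Altogether,
\[
q|_{z=\zeta}=q^a|_{z=\zeta^a}+\big[\psi^s_{\tau\tau}+\psi^s_z-6h\psi^s_\tau-2h_\tau\psi^s\big]_{z=0}+\tO(E).
\]
Up to $\tO(E)$, the bracket equals $\lambda^{-6-\delta}\re\sum_je^{i\lambda^2y^1+ij\lambda\tau}d_j$, where
\[
d_{\pm1}=\lambda\big(\pm2i\partial_\tau A_{\pm1}-i\partial_1A_{\pm1}+\Lambda FA_{\mp1}\big),\qquad d_{\pm3}=-8\lambda^2A_{\pm3}-5\lambda\Lambda FA_{\pm1}.
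\]
These vanish by \eqref{eq:envelope} and the choice of $A_{\pm3}$. The estimate \eqref{eq:qa} completes the proof.
\end{proof}

The relative energy may grow faster than the surface wave, so we need an explicit bound for its rate.

\begin{lemma}\label{lem:rate}
There is a function $\mathfrak b(t)$ such that, for $0\le t'\le t\le t_*$ and large $\lambda$,
\[
\sgn(p')\,q\le\mathfrak b(t)|p'|+\tO\big((\lambda^{-6}+E)\langle\bar y\rangle^{-2}\big),\qquad\int_{t'}^t\mathfrak b\le\tfrac95\Lambda(t-t')+1 .
\]
\end{lemma}
\begin{proof}
Everywhere $|q|\le C\Lambda/\lambda$, with $C$ independent of $\lambda$. Thus for a large constant $K_0$ we have $|q|\le\frac\Lambda{10}|p'|$ where $|\bar z|\ge K_0$.

For $|\bar z|\le K_0$ we have $\partial_zp'=-1+\tO(\lambda^{-1})$ and $\partial_zq=\partial_{\bar\tau}^2\partial_{\bar z}\Psi_0+\tO(\lambda^{-1})$. Comparing the equation for the modes of $\Psi_0$ with its constant coefficient limit gives
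\[
\frac{q-q|_{z=\zeta}}{p'}=4\Lambda\,\mathfrak m\sin2\bar\tau+\tO(\lambda^{-1}),\qquad\mathfrak m=\int e^{i\xi\cdot\bar y}\hat F(\xi)\,\frac{\sin(\bar z\sqrt{4-|\xi|^2})}{\bar z\sqrt{4-|\xi|^2}}\ud\xi .
\]
Clearly $\mathfrak m\le1$. Since the support of $\hat F$ is small, $\mathfrak m$ is close to $F(\bar y)\sin(2\bar z)/(2\bar z)$, uniformly in $\bar y$ and $\bar z\in\bbR$. The latter function is at least $-1/\pi$, so $\mathfrak m\ge-\frac13$. In this region $\bar\tau=\lambda\arsinh t+o(1)$. We may therefore take
\[
\mathfrak b=\Lambda\big(4\max(\mathfrak s,0)+\tfrac43\max(-\mathfrak s,0)+\tfrac1{10}\big),\qquad\mathfrak s=\sin(2\lambda\arsinh t),
\]
and use Lemma~\ref{lem:residual}. Each oscillation of $\mathfrak s$ lasts $O(\lambda^{-1})$. The mean of $\mathfrak b/\Lambda$ over it is $\frac{16}{3\pi}+\frac1{10}+o(1)<\frac95$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:inflation}}
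\textbf{Step 1: The datum.} At $t=0$ we have $V'=((1+\psi_\tau)/x^3,0,0,0)$. Let $\varphi_2\in C_c^\infty(B_{2r})$ equal one on $B_r$, and let $\varphi_3\in C_c^\infty(-1,1)$ equal one near $0$. Define
\begin{equation}\label{eq:L}
L'=\frac{x^3}{1+\varphi_2\psi_\tau|_{\tau=0}},\qquad L=L'-\varphi_3(\lambda^2z)\frac{\Delta L'}{2|\partial_xL'|^2}(L'-1)^2 .
\end{equation}
Then $\Delta L=0$ on $\{L'=1\}$. The bounds for $\Psi$ and \eqref{eq:psis} give $\|L'-x^3\|_{H^j}=\tO(\lambda^{j-3})$ for $j\le3$.

For $|z|\le\lambda^{-2}$ we have $\Delta L'=\tO(\lambda^{-1}\langle\bar y\rangle^{-2})$, because $\Psi_0$ and $\partial_{\bar z}^2\Psi_0$ vanish at $\bar z=0$. Each further derivative costs at most $\lambda^2$. Thus $\{L<1\}=\{L'<1\}$, and
\begin{equation}\label{eq:LL}
\|L-L'\|_{H^j}=\tO(\lambda^{2j-7}),\qquad j\le3 .
\end{equation}
The boundary is given by $g=\varphi_2\psi_\tau$, evaluated at $\tau=0$ and $x^3=1+g$. Implicit differentiation gives $\partial^jg=\tO(\lambda^{j-3}\langle\bar y\rangle^{-2})$ for $j\le2$, and $\partial^3g=\tO(\lambda^{1-\delta}\langle\bar y\rangle^{-2})$. Hence $\|g\|_{H^3}=\tO(\lambda^{-\delta})$. This proves (a) for large $\lambda$.

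\textbf{Step 2: Comparison.} Let $(\Omega,V)$ be a solution as in (b), on a subinterval $[0,t_0]$ of $[0,t_*]$. Put $\calR(t)=\int_{B_{r-t}}J^0\ud x$. By \eqref{eq:LL}, $\calR(0)^{1/2}=\tO(\lambda^{-7})$. Since $J$ is causal, its flux out of the backward light cone is nonnegative.

Let $\mu(t,y)$ be the length of the vertical section of $\mathcal G_t\cap B_{r-t}$ above $y$. Since $\partial p'/\partial x^3\simeq-1$, we have $\|\mu\|_{L^2}^2\lesssim\calR$. Lemmas~\ref{lem:rel} and~\ref{lem:rate}, together with \eqref{eq:div}, now give
\[
\frac{\mathrm d\calR}{\mathrm dt}\le(\mathfrak b+C)\calR+\tO(\lambda^{-7}e^{\Lambda t/2})\,\calR^{1/2}.
\]
It follows that
\begin{equation}\label{eq:close}
\calR(t)^{1/2}=\tO(\lambda^{-7}e^{9\Lambda t/10})=\tO(\lambda^{-26/5}).
\end{equation}

\textbf{Step 3: Growth of the boundary.} At time $t$ write $\{p'=0\}$ and $\{p^a=0\}$ as graphs $x^3=f'(y)$ and $x^3=f^a(y)$. With $\tau=\arsinh t$, Lemma~\ref{lem:residual} gives
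\[
f'=f^a+\frac{\lambda^{-5-\delta}}{\sqrt{1+t^2}}\re\Big(ie^{i\lambda^2y^1}\big(e^{i\lambda\tau}A_1-e^{-i\lambda\tau}A_{-1}\big)\Big)+\tO(E).
\]
Let $\vartheta(y)=e^{-i\lambda^2y^1}\varphi_4(\lambda y)$, where $\varphi_4\in C_c^\infty$ equals one on $\{F>1-\delta\}$. Since $\partial_y^jf^a=\tO(\lambda^j)$, integration by parts shows that $\int f^a\vartheta$ decays faster than any power of $\lambda$. The same is true of the contribution of the conjugate exponential.

By \eqref{eq:growth}, we can choose $t_0\le t_*$ within $O(\lambda^{-1})$ of $t_*$ so that the two remaining terms do not cancel. This choice does not depend on the solution. At that time
\[
\Big|\int f'\vartheta\ud y\Big|\gtrsim\lambda^{-6-2\delta}.
\]
By \eqref{eq:close}, $\int(f-f')\vartheta\ud y=\tO(\lambda^{-31/5})$, which is smaller because $\delta<\frac1{10}$. Finally $\|\vartheta\|_{H^{-s}}\lesssim\lambda^{-1-2s}$. Therefore
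\[
\|f\|_{H^s(|y|<r/4)}\gtrsim\lambda^{2s-5-2\delta},
\]
and the right side tends to infinity. This proves (b).\qed

\subsection{Proof of Theorem~\ref{thm:ill}}
Take a smooth convex body in $\{x^3<1\}$ whose boundary contains the disc $\{x^3=1,\ |y|\le2\}$. Choose a smooth positive function $L_0$ near its closure such that $L_0-1$ is a defining function of the body, and $L_0=x^3$ near the disc of radius one. The correction in \eqref{eq:L}, with a sufficiently thin cutoff about the boundary, arranges that $\Delta L_0=0$ on the boundary. It does not change $L_0$ near that disc.

Choose disjoint balls of radii $2r_j$, centered on the disc and converging to its center, on which $L_0=x^3$. Choose $s_j\downarrow\frac52$ and $\ep_j\le c\,2^{-j}r_j$, with $c$ small. Let $L_j$ and $t_j$ be given by Proposition~\ref{prop:inflation} for $(s_j,\ep_j,r_j)$, translated to the $j$th ball. Put
\[
L=L_0+\sum_j(L_j-x^3).
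\]
The series converges in $H^s$ for each $s<3$, and its sum is small in $C^1$. The corresponding series of boundary graphs converges in $H^3$. The trace of $\Delta L$ on $\{L=1\}$ vanishes away from one point, so it vanishes. The datum \eqref{eq:rest} therefore has an $H^3$ boundary and belongs to $\calD^s$ for every $s\in(\frac52,3)$.

Suppose it has a solution of class $H^s$ on $[0,T]$, with $s>\frac52$. The boundary depends continuously on time in $C^1$. For small $t$ it is thus a graph over $\{|y|<1\}$ near the disc, with bounded $H^s$ norm. It moves more slowly than light, so the hypotheses of part (b) hold in the $j$th ball for all large $j$. Once $s_j\le s$, the $H^s$ norm of the graph at time $t_j$ is at least $1/\ep_j$. This is a contradiction.\qed

\appendix
\section{Smooth compatible data}

The following is a nonlinear version of the approximation of compatible data in \cite{RM}. A quantitative Newtonian counterpart is given in \cite{LZ}.

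\begin{lemma}\label{lem:density}
Let $s=k+\theta$ with $k\ge3$ and $0\le\theta<\frac12$. Then $\calD^\infty$ is dense in $\calD^s$.
\end{lemma}
\begin{proof}
We use that composition with, and inversion of, $H^s$ diffeomorphisms are continuous operations in $H^s$ for $s>\frac52$ \cite{IKT}. The domain is simply connected, so the covector $V$ equals $(\phi_1,\partial_x\phi_0)$ with $\phi_0\in H^{s+1}$ and $\phi_1\in H^s$. Extend $\phi_0,\phi_1$ to $\bbR^3$ and mollify them and $\eta$. This gives smooth curl free pairs which converge to the datum in $H^s$. For $j<k$ the defects $D_V^jp|_\Sigma$ tend to zero in $H^{s-j-1/2}(\Sigma)$. We remove the defects one order at a time.

For $j=0$, change $\phi_1$ by a Sobolev extension so that $V^0=(1+\sum_i(V^i)^2)^{1/2}$ on the boundary. This change tends to zero in $H^s$. For $j\ge1$, let $d$ be a smooth defining function of the mollified domain. Add to $\phi_0$ and $\phi_1$ smooth functions of the form
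\begin{equation}\label{eq:jets}
\frac{f\,d^{j+1}}{(j+1)!}+O(d^{j+2}),\qquad\frac{f\,|\partial_xd|\,d^j}{j!}+O(d^{j+1}).
\end{equation}
On the boundary this leaves $\nabla^iV$ unchanged for $i<j$. It changes $\nabla^jV$ by $f\,\mathfrak l^{\otimes(j+1)}$, where $\mathfrak l=(|\partial_xd|,\partial_xd)$ is a null covector. The earlier conditions are thus preserved, and $D_V^jp$ changes by $-f\,\mathfrak l(V)^{j+1}$. Since $V$ is timelike, $\mathfrak l(V)\ne0$, and one choice of $f$ removes the $j$th defect.

For $1\le j<k$ we must check that the correction tends to zero, although the domains are bounded only in $H^s$. In the definition of $\Phi_\eta$, replace $\eta$ by $e^{cz\sqrt{1-\Delta_\Sigma}}\eta$ for $z\le0$, with $c>0$ small. This gives another $H^s$ parametrization $\tilde\Phi$ of the same domain. Let $d$ be the corresponding coordinate $z$. The matrix $\mathsf A=(\partial\tilde\Phi)^{-1}$ and the function $z\partial\mathsf A$ are bounded in the algebra $H^{s-1}(\Omega_*)$.

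We have $f\to0$ in $H^{s-j-1/2}(\Sigma)$. A right inverse of the trace map gives smooth functions $u_0,u_1$ on $\Omega_*$, supported in the collar, with the jets \eqref{eq:jets}. They tend to zero in $H^{s+1}$ and $H^s$ respectively. Since $\partial u_0=0$ on $\Sigma$, Hardy's inequality gives $z^{-1}\partial u_0\to0$ in $H^{s-1}$. The Cartesian gradient of $u_0$ is $\mathsf A\partial u_0$, and
\[
\partial(\mathsf A\partial u_0)=(z\partial\mathsf A)(z^{-1}\partial u_0)+\mathsf A\partial^2u_0\to0\quad\text{in }H^{s-1}.
\]
The change in $V$ therefore tends to zero in $H^s$.

For $j\ge k$ we keep the smooth domain fixed and multiply \eqref{eq:jets} by a cutoff to $|d|<\ep_j$. The change in $V$ is $O(\ep_j^{\,j+1/2-r})$ in $H^r$. Since $j+\frac12>s$, we can make it smaller than $2^{-j}\ep$ in $H^{\max(s,j)}$, for any given $\ep>0$. The sum of these corrections converges in $C^\infty$, and the resulting pair satisfies all compatibility conditions. Finally, the approximations converge in $C^1$ and have $p|_\Sigma=0$. So \eqref{eq:taylor} holds for them with a constant tending to $c_0$.
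\end{proof}

\end{document}
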